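\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Transport of Gaussian measures by NLS on $\Sp$]
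{Quasi-invariance and singularity of Gaussian measures for NLS on the $2d$ sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the cubic Schr\"odinger equation on the two-dimensional sphere
transports Gaussian measures. We prove that the measure with covariance
$(1-\Delta)^{-\alpha}$ is quasi-invariant for every $\alpha>1$, that is, whenever
it is carried by functions. This holds on the lifespan of the solutions, and for
all times if $\alpha>\frac53$. We then multiply the covariance by a positive
function of the normalized angular momentum, which changes neither the regularity
of the data nor the invariance under the linear flow. For $\alpha>3$ we show that,
unless this function is constant, the law of the solution is singular to the
initial law at every nonzero time. Both results come from the resonant interaction
between high and low frequencies, which shifts the phase of a spherical harmonic by
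an amount depending on the great circle that carries it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}

A measure is quasi-invariant under a flow if its images are equivalent to it.
Every almost sure property of the data then holds for the solution at each time.
For a Gaussian measure and a Hamiltonian flow this is automatic in finite
dimension, but it may fail for a partial differential equation. We study the
question on the round sphere, where the geometry turns out to select the measures
that survive.

\subsubsection{The cubic Schr\"odinger equation on the sphere}

We consider
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\Delta u=|u|^2u,\qquad (t,x)\in\R\times\Sp .
\end{equation}
Burq, G\'erard and Tzvetkov proved that \eqref{NLS} is locally well posed in $H^s$
for $s>\frac14$, and that the flow is not uniformly continuous for
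$0\le s<\frac14$ \cite{BGT05,BGT02}. Hani \cite{Hani} obtained global solutions for
$s>\frac23$.

Let $\pi_n$ be the projector on the spherical harmonics of degree $n$. Burq, Camps,
Latocca, Sun and Tzvetkov \cite{BCLST} singled out the resonant term
\begin{equation}\label{sing}
2\sum_{n\ne m}\pi_n\big(|\pi_mu|^2\,\pi_nu\big).
\end{equation}
Its analogue on a flat torus is essentially a constant phase. On the sphere,
harmonics can concentrate on great circles, and $|\pi_mu|^2$ has different averages
on different circles. It is shown in \cite{BCLST} that, as a consequence, the
second Picard iterate of Gaussian data gains no regularity. The term \eqref{sing}
generates a unitary flow on each eigenspace. This was used in \cite{BCST} to
construct local solutions for Gaussian data of any positive regularity.

\subsubsection{Transport of Gaussian measures}

The systematic study of quasi-invariance for Hamiltonian equations began with
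Tzvetkov \cite{Tz}. For Schr\"odinger equations on the circle we refer to
\cite{OT,PTV,FT,Kn}. Sun and Tzvetkov \cite{ST} treated the quintic equation on
$\mathbb T^3$ with covariance $(1-\Delta)^{-\alpha}$, $\alpha\ge10$. They asked
whether quasi-invariance can persist for that model at regularities where the flow
has to be constructed by probabilistic means. On $\mathbb T^2$, Tolomeo and
Visciglia \cite{TV} reached $\alpha>2$, which means data of finite energy, for all
defocusing odd powers. In the opposite direction, singularity is known for the
Szeg\H o equation at low regularity \cite{CT}, and for energy-critical and
supercritical Schr\"odinger equations \cite{Coe}.

We know of no result of either kind for the Schr\"odinger equation on a curved
surface. By \cite{BCLST}, quasi-invariance on $\Sp$ cannot come from nonlinear
smoothing, and it is natural to ask whether \eqref{sing} destroys it. We show that
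the answer depends on the isotropy of the measure.

\subsection{Set up and main results}

The sphere has volume $1$. Set $\Lambda=(1-\Delta)^{1/2}$ and
$\lambda_n^2=n^2+n+1$. Let $(Y_{n,k})_{|k|\le n}$ be the usual orthonormal basis of
$\cE_n=\pi_nL^2$, and let $g_{n,k}$ be independent standard complex Gaussian
variables. Given $\alpha>1$ and a positive $a\in C^1([-1,1])$, we denote by
$\mu_{\alpha,a}$ the law of
\begin{equation}\label{data}
\phi=\sum_{n\ge0}\sum_{|k|\le n}\lambda_n^{-\alpha}\,a(k/\lambda_n)^{1/2}\,
g_{n,k}\,Y_{n,k}.
\end{equation}
We write $\mu_\alpha=\mu_{\alpha,1}$ for the isotropic measure. All these measures
are invariant under $e^{it\Delta}$ and have Cameron--Martin space $H^\alpha$. Their
samples have regularity just below
\[
s:=\alpha-1 .
\]

Let $\cD_t$ be the set of data for which Duhamel's formula has a solution between
the times $0$ and $t$ that is continuous in $L^2$ and bounded in some H\"older
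space $\cC^\delta$, $\delta>0$. By Gronwall's lemma in $L^2$, solutions in
$L^2_tL^\infty_x$ are unique and depend continuously on the data in bounded sets of
that space. Hence $\cD_t$ is a countable union of compact subsets of $L^2$, and the
flow is a Borel bijection $\Phi_t:\cD_t\to\cD_{-t}$ with inverse $\Phi_{-t}$.

\begin{theorem}\label{thm:qi}
Let $\alpha>1$.
\begin{enumerate}
\item[(i)] We have $\mu_\alpha(\cD_t)\to1$ as $t\to0$. If $\alpha>\frac53$, then
$\mu_\alpha(\cD_t)=1$ for all $t\in\R$.
\item[(ii)] For every $t\in\R$, the image of $\mu_\alpha|_{\cD_t}$ under $\Phi_t$
is equivalent to $\mu_\alpha|_{\cD_{-t}}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sing}
Let $\alpha>3$ and suppose that $a$ is not constant. For every $t\ne0$, the
measures $(\Phi_t)_*\mu_{\alpha,a}$ and $\mu_{\alpha,a}$ are mutually singular.
\end{theorem}

Several remarks are in order.
\begin{itemize}
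\item The condition $\alpha>1$ is exactly the condition $\mu_\alpha(L^2)=1$. The
energy is infinite for $\alpha\le2$, and for $\alpha\le\frac54$ the data lie below
the deterministic theory of \cite{BGT05}. Our solutions are obtained from the
transport of the measure, without using \cite{BCST}.
\item The size of the coupling constant plays no role, so Theorem \ref{thm:qi}
covers every constant $a$. Thus, for $\alpha>3$, the measure $\mu_{\alpha,a}$ is
quasi-invariant \emph{if and only if} $a$ is constant. Singularity occurs here for
an energy-subcritical equation and for arbitrarily regular data.
\item We do not prove global existence for $1<\alpha\le\frac53$, a question raised
in \cite{BCST}. We also do not treat nonconstant $a$ for $\alpha\le3$.
\end{itemize}

The term \eqref{sing} drives both proofs. It preserves each $\|\pi_nu\|_{L^2}$, so
it does not change the density of $\mu_\alpha$. What remains is a normal form
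reduction as in \cite{OT,ST}, and we meet a cancellation related to the one found
in \cite{ST}. The usual multilinear estimates lose powers of the frequency on the
sphere, because of concentration on great circles. We remove this loss for bounded
functions in Proposition \ref{prop:bil}, and we use the bound on the solution
inside Gaussian moments by a decoupling argument. Building a flow from
quasi-invariance follows an idea of \cite{FT}, and combining space-time bounds with
bounds on the measure follows \cite{TV}.

When $a$ is not constant, the phase produced by \eqref{sing} does not commute with
the covariance. The commutator has order $-1$, so it fails to be Hilbert--Schmidt
by a logarithm. As in \cite{CT}, we detect singularity with a quadratic function of
the high frequencies.

\subsection*{Organization of the article}
Section \ref{sec:sph} contains the bilinear estimate. Section \ref{sec:prep}
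presents the Gaussian tools and the modified energy. Theorem \ref{thm:qi} is proved
in Section \ref{sec:main} and Theorem \ref{thm:sing} in Section \ref{sec:sing}.

\subsection*{Notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\Sp)$, $\la x\ra=1+|x|$ and
$u_n=\pi_nu$. The number $\epsilon>0$ is arbitrarily small. Frequencies $K,M,N$ are
dyadic, and $n\approx N$ means $N/2\le\lambda_n\le2N$. Let $0\le\chi\le1$ be
smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$S_N=\chi(\Lambda/N)$, $P_N=S_N-S_{N/2}$ and
$\|f\|_{\cC^\delta}=\sup_NN^\delta\|P_Nf\|_\infty$. We use the standard
consequences of the functional calculus (see \cite{BGT04}). These are the uniform
$L^p$ bounds on $S_N$, Bernstein's inequalities, the tame product estimates in
Sobolev and Besov spaces, and
\begin{equation}\label{comm}
\|[\rho(\Lambda/K),V]\|_{L^2\to L^2}\lesssim K^{-1}\|V\|_{C^1},
\qquad\rho\in C_c^\infty(0,\infty).
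\end{equation}

\section{Spherical harmonics}\label{sec:sph}

\subsection{Products of spherical harmonics}

The kernel of $\pi_n$ is $\cK_n(x,y)=(2n+1)L_n(x\cdot y)$, where $L_n$ is the
Legendre polynomial. Set
\[
\Gamma(n_1,\dots,n_r)=\frac12\int_{-1}^1L_{n_1}\cdots L_{n_r},\qquad
c_{nml}=(2n+1)(2m+1)\Gamma(n,m,l).
\]
The operator with kernel $\cK_{n_1}\cdots\cK_{n_r}$ acts on $\cE_l$ as the scalar
$\Gamma(n_1,\dots,n_r,l)\prod_i(2n_i+1)$. Expanding a product of Legendre
polynomials and evaluating at $1$ gives
\begin{equation}\label{sumrule}
\sum_l(2l+1)\Gamma(n_1,\dots,n_r,l)=1,\qquad\text{so that}\quad\sum_nc_{nml}=2m+1 .
\end{equation}
By Adams' formula \cite{Adams}, $\Gamma(n,m,l)$ vanishes unless $n+m+l=2g$ is even
and $n,m,l\le g$. In that case it equals
$\frac{A_{g-n}A_{g-m}A_{g-l}}{(2g+1)A_g}$, where $A_k=4^{-k}\binom{2k}k$. Hence
\begin{equation}\label{adams}
0\le\Gamma(n,m,l)\lesssim
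\big(\la n+m+l\ra\la n+m-l\ra\la n-m+l\ra\la m-n+l\ra\big)^{-1/2}.
\end{equation}
We also have
\begin{equation}\label{four}
\Gamma(n_1,n_2,n_3,n_4)=\sum_l(2l+1)\Gamma(n_1,n_2,l)\Gamma(n_3,n_4,l)\ge0 .
\end{equation}

As a representation of $SO_3$, $\cE_n\otimes\cE_m$ contains one copy of $\cE_l$ for
each $|n-m|\le l\le n+m$. Let $\Pi_l$ be the projector on this copy. By Schur's
lemma, $\|\pi_l(hf)\|_2^2$ is a multiple of $\|\Pi_l(h\otimes f)\|^2$. Summing over
orthonormal bases identifies the constant, and we get
\begin{equation}\label{CG}
\|hf\|_2^2=\sum_lc_{nml}\|\Pi_l(h\otimes f)\|^2,\qquad h\in\cE_n,\ f\in\cE_m .
\end{equation}

Let $J=-ix\times\nabla$ be the angular momentum, so that $|J|^2=-\Delta$ and
$J_3Y_{n,k}=kY_{n,k}$. For $e\in\Sp$, set $J_e=e\cdot J$ and let $G_e\in\cE_n$ be a
unit vector with $J_eG_e=nG_e$. The density $|G_e|^2$ is proportional to
$(1-(x\cdot e)^2)^n$, so it concentrates on the great circle $e^\perp$. If $p_e$ is
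the projector on $G_e$, then on $\cE_n$
\begin{equation}\label{beams}
(2n+1)\int p_e\,de=\mathrm{Id},\qquad(2n+1)\int e\,p_e\,de=\frac J{n+1}.
\end{equation}
Both identities hold up to a constant by Schur's lemma, because
$\operatorname{End}(\cE_n)$ contains each $\cE_l$ at most once. The constants are
found by taking traces, after multiplying the second identity by $J$.

\subsection{Concentration and a bilinear estimate}

Set $\cS f=(\sum_n|\pi_nf|^2)^{1/2}$.

\begin{proposition}\label{prop:bil}
If $f$ has spectrum in $\{m\approx M\}$ and $h$ has spectrum in
$\{\lambda_n\ge M/2\}$, then
\[
\|\cS h\,\cS f\|_2\lesssim\|h\|_2\,
\min\big(M^{1/4}\|f\|_2,\ \log^2(2M)\|f\|_\infty\big).
\]
\end{proposition}

The first bound is that of \cite{BGT05}. The second is in the spirit of the
Kakeya--Nikodym estimates of \cite{BS,MSXY}, which concern individual
eigenfunctions. Here only $f$, and not each $\pi_mf$, is assumed to be bounded.

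\begin{proof}
It suffices to bound $\sum_m\|hf_m\|_2^2$ for $h\in\cE_n$. The case $n=0$ is
trivial, so we assume $n\ge1$. Then $m\lesssim n$.

\smallskip\noindent\textbf{Step 1: removing small values of $l$.}
On $\cE_n$ let $B=\sum_{j=1}^3\one(|J_j|\ge n/2)$. From
$n^2\le|J|^2\le\frac34n^2+n^2B$ we get $B\ge\frac14$. Writing $h=BB^{-1}h$, we may
therefore assume that $h$ lies in the range of $\one(J_{e_0}\ge n/2)$ for some
$e_0$.

Split $f$ according to the sign of $J_{e_0}$. This costs a factor $\log(2M)$ in
$L^\infty$, the $L^1$ norm of a Dirichlet kernel. Conjugating the negative part
does not change $|hf_m|$, so we may assume that $f$ lies in the range of
$\one(J_{e_0}\ge0)$. Then only the terms $l\ge n/2$ occur in \eqref{CG}.

\smallskip\noindent\textbf{Step 2: comparison with Gaussian beams.}
For a function $\varphi$ on $\{-m,\dots,m\}$, consider the operator
\[
T_\varphi=(2n+1)\int p_e\otimes\varphi(J_e)\,de\qquad\text{on }\cE_n\otimes\cE_m .
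\]
It commutes with rotations, so it acts on the range of $\Pi_l$ as a scalar
$t_l(\varphi)$. By \eqref{beams}, $t_l$ is a probability measure. Its mean is the
eigenvalue of $(n+1)^{-1}\sum_jJ_j\otimes J_j$, which is
$\frac{l(l+1)-n(n+1)-m(m+1)}{2(n+1)}$. Writing $d_\pm=t_l(m\mp k)$, we find
\[
d_+=\frac{(n+m-l)(n+m+l+1)+2m}{2(n+1)},\qquad
d_-=\frac{(l-n+m)(l+n-m+1)}{2(n+1)},
\]
and $d_++d_-=2m$. Thus $1+d_+\lesssim\la n+m-l\ra$. For $l\ge n/2$ we have
$\la l-n+m\ra\la l+n-m\ra\gtrsim n$, and so
$1+d_-\lesssim n^{-1}\la l-n+m\ra\la l+n-m\ra$. By \eqref{adams} and Jensen's
inequality,
\[
c_{nml}\lesssim\frac M{\sqrt{(1+d_+)(1+d_-)}}
\lesssim M^{1/2}\sum_\pm(1+d_\pm)^{-1/2}\lesssim M^{1/2}t_l(\varphi),
\qquad\varphi(k)=(1+m-|k|)^{-1/2}.
\]
Hence $\|hf_m\|_2^2\lesssim M^{1/2}\la T_\varphi(h\otimes f_m),h\otimes f_m\ra$.
Summing over $m$ and using \eqref{beams} gives
\begin{equation}\label{KN}
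\sum_m\|hf_m\|_2^2\lesssim M^{1/2}\|h\|_2^2\,\sup_e\sum_{m,k}
\frac{|\la f,Y^e_{m,k}\ra|^2}{(1+m-|k|)^{1/2}},
\end{equation}
where $Y^e_{m,k}$ are the harmonics with axis $e$. This proves the first bound.

\smallskip\noindent\textbf{Step 3: concentration.}
Take $e=e_3$ and a dyadic $H$ with $1\le H\lesssim M$. Let $g$ be the projection of
$f$ on the harmonics with $1+m-|k|\le H$, and set $\theta^2=H/M$. Recall that
\[
x_3Y_{m,k}=b_{m+1,k}Y_{m+1,k}+b_{m,k}Y_{m-1,k},\qquad
b_{m,k}^2=\frac{m^2-k^2}{4m^2-1}.
\]
It follows that $\|x_3g\|_2\lesssim\theta\|g\|_2$. Cauchy--Schwarz with the weight
$1+x_3^2/\theta^2$ then gives $\|g\|_1\lesssim\theta^{1/2}\|g\|_2$. Since
$\|g\|_2^2=\la f,g\ra\le\|f\|_\infty\|g\|_1$, we obtain
$\|g\|_2^2\lesssim(H/M)^{1/2}\|f\|_\infty^2$. So each dyadic range of $1+m-|k|$
contributes $O(\|h\|_2^2\|f\|_\infty^2)$ to \eqref{KN}. There are $O(\log2M)$ such
ranges.
\end{proof}

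\section{Preparations}\label{sec:prep}

In this section and the next, $\phi$ has law $\mu_\alpha$. We fix
\[
\sigma=s-\tfrac14\min(s,1),\qquad0<\delta\le\tfrac14\min(s,1).
\]

\subsection{Gaussian measures}

We use the following classical bounds for $p\ge2$; see \cite{Janson,dlPG}. A
centered Gaussian vector in a normed space satisfies
$(\E\|X\|^p)^{1/p}\lesssim\sqrt p\,\E\|X\|$. A polynomial of degree $d$ in Gaussian
variables satisfies $\|F\|_{L^p_\omega}\le p^{d/2}\|F\|_{L^2_\omega}$. For
independent standard Gaussian vectors $g,g'$, the Hanson--Wright inequality reads
\begin{equation}\label{HW}
\|\la Tg,g'\ra\|_{L^p_\omega}\lesssim\sqrt p\,\|T\|_{HS}+p\,\|T\|_{op}.
\end{equation}

The field $v=S_N\phi$ has covariance $\sum_m\gamma_m\cK_m$ with
$0\le\gamma_m\le\lambda_m^{-2\alpha}$. The pointwise variance of $P_Kv$ is
$O(K^{-2s})$. By Bernstein's inequality,
$\E(\|v\|_{\cC^{2\delta}}+\|v\|_{H^\sigma})\lesssim1$ uniformly in $N$.

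The next lemma is the usual decoupling argument \cite{dlPG} with a weight. If $F$
is a real-multilinear form of degree $d$, we write $\wick{F(v)}$ for the projection
of $F(v,\dots,v)$ on the Wiener chaos of order $d$.

\begin{lemma}\label{lem:dec}
Let $v^1,\dots,v^d$ be independent copies of $v$, and let $\|\cdot\|$ be a norm
with $\E\|v\|\lesssim1$. For fixed $r\ge0$, and uniformly in $p\ge2$,
\[
\Big\|\frac{\wick{F(v)}}{(1+\|v\|)^r}\Big\|_{L^p_\omega}\lesssim
\Big\|\frac{F(v^1,\dots,v^d)}{(1+\max_i\|v^i\|)^r}\Big\|_{L^p_\omega}.
\]
\end{lemma}

\begin{proof}
Realize $v=d^{-1/2}\sum_iv^i$. The vectors $z^i=v^i-d^{-1/2}v$ are independent of
$v$. The conditional expectation of $F(v^1,\dots,v^d)$ given $v$ lies in the chaos
of order $d$ and has leading part $d^{-d/2}F(v,\dots,v)$. So it equals
$d^{-d/2}\wick{F(v)}$.

Now fix $v$. By hypercontractivity and the Paley--Zygmund inequality,
$|F(v^1,\dots,v^d)|\ge\frac12d^{-d/2}|\wick{F(v)}|$ with probability at least
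$c_d>0$. For $C$ large, $\max_i\|z^i\|\le C$ with probability at least $1-c_d/2$.
On the intersection of these two events,
$1+\max_i\|v^i\|\le(1+C)(1+\|v\|)$. Integrating in $v$ concludes the proof.
\end{proof}

\subsection{The modified energy}

Let $u^N$ solve the finite-dimensional Hamiltonian system
\[
i\partial_tu^N+\Delta u^N=S_N(|v^N|^2v^N),\qquad v^N=S_Nu^N,\qquad
u^N(0)=\one_{\Lambda\le2N}\,\phi .
\]
It is global by conservation of mass. Set
$D_N(t)=\|\Lambda^\alpha u^N(t)\|_2^2-\|\Lambda^\alpha u^N(0)\|_2^2$. By
Liouville's theorem, every Borel function $g\ge0$ satisfies
\begin{equation}\label{liouville}
\E\big[g(v^N(t))\,e^{-D_N(t)}\big]=\E\big[g(S_N\phi)\big].
\end{equation}

For a symbol $\kappa$ depending on $\vec n=(n_1,n_2,n_3,n_4)$, let
\[
\cQ_\kappa(f_1,f_2,f_3,f_4)=\sum_{\vec n}\kappa(\vec n)
\int\pi_{n_1}f_1\,\overline{\pi_{n_2}f_2}\,\pi_{n_3}f_3\,\overline{\pi_{n_4}f_4},
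\]
and write $\cQ_\kappa(v)=\cQ_\kappa(v,v,v,v)$. Define
\[
\Omega=\lambda_{n_1}^2-\lambda_{n_2}^2+\lambda_{n_3}^2-\lambda_{n_4}^2,\qquad
\Psi=\lambda_{n_1}^{2\alpha}-\lambda_{n_2}^{2\alpha}
+\lambda_{n_3}^{2\alpha}-\lambda_{n_4}^{2\alpha},
\]
\[
\kappa_0=\Psi\one_{\Omega=0},\qquad\kappa_1=\frac\Psi\Omega\one_{\Omega\ne0},\qquad
\kappa_2=\chi(\lambda_{n_4}/N)^2\,\kappa_1 .
\]
After symmetrization, $D_N'=\frac i2\cQ_\Psi(v^N)$. The term \eqref{sing}
corresponds to $\{n_1,n_3\}=\{n_2,n_4\}$. There $\Psi=0$, so this term has
disappeared. Since $\partial_tv^N=i\Delta v^N-iS_N^2(|v^N|^2v^N)$, we obtain
\begin{equation}\label{energy}
D_N(t)=R(v^N(t))-R(v^N(0))+\int_0^tF(v^N(t'))\,dt',
\end{equation}
where
\[
R(v)=-\tfrac12\cQ_{\kappa_1}(v),\qquad
F(v)=\tfrac i2\cQ_{\kappa_0}(v)-2\Im\cQ_{\kappa_2}(v,v,v,|v|^2v).
\]

\subsection{Admissible symbols}

Only quadruples in which each index is at most the sum of the others contribute,
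and we consider no others. Let $N_1\ge N_2\ge N_3\ge N_4$ be the dyadic sizes of
the $\lambda_{n_i}$ in decreasing order. Then $N_1\sim N_2$, and the two largest
indices differ by $O(N_3)$.

Call $\vec n$ \emph{critical} if $\{n_1,n_3\}\cap\{n_2,n_4\}=\emptyset$ and
$|\Omega|\le\lambda_*^2/10$, where $\lambda_*\sim N_3$ is the third largest of the
$\lambda_{n_i}$. Call a symbol \emph{admissible} if
\[
|\kappa(\vec n)|\lesssim N_1^{2s}
\big(1+\one_{\rm crit}\,N_3^2\la\Omega\ra^{-1}\big).
\]

\begin{lemma}\label{lem:symb}
\begin{enumerate}
\item[(a)] The symbols $\kappa_0,\kappa_1,\kappa_2$ are admissible.
\item[(b)] In a dyadic block, fix any two indices. The sum of
$\one_{\rm crit}\la\Omega\ra^{-1}$ over the other two is $O(N_1^\epsilon)$.
\item[(c)] Let $\vec n$ be critical with $N_4\ll N_3$. Let $x,y,z$ be its three
largest indices, one of them possibly changed by $O(N_4)$. Then
$\Gamma(x,y,z)\lesssim(N_1N_3)^{-1}$.
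\item[(d)] If $\vec n$ is critical, then
$\Gamma(\vec n)\lesssim N_1^\epsilon(N_1N_3)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $|\Psi|\lesssim N_1^{2s}(|\Omega|+N_3^2)$. If the two largest indices
carry opposite signs in $\Omega$, this follows from the mean value theorem. If they
carry the same sign, it follows from $N_1^2\lesssim|\Omega|+N_3^2$. When two
indices of opposite signs are equal, the mean value theorem gives the better bound
$|\Psi|\lesssim N_1^{2s}|\Omega|$.

(b) Fixing $\Omega$ determines either $(n-m)(n+m+1)\ne0$ or $(2n+1)^2+(2m+1)^2$,
where $n,m$ are the free indices. The divisor bounds in $\mathbb Z$ and
$\mathbb Z[i]$ leave $O(N_1^\epsilon)$ solutions. The sum over $\Omega$ costs a
logarithm.

(c) Before the change, and after relabeling,
$|\lambda_x^2-\lambda_y^2-\lambda_z^2|\le\lambda_z^2/5$ with
$\lambda_y\ge\lambda_z=\lambda_*$. Then $x\ge y$ and
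$(\lambda_y+\lambda_z)^2-\lambda_x^2\ge\lambda_y\lambda_z$. So $x+y\pm z\sim N_1$,
while $x+z-y\gtrsim N_3$ and $y+z-x\gtrsim N_3$. These bounds survive a change of
size $O(N_4)$, and we apply \eqref{adams}.

(d) If $N_4\ll N_3$, combine (c), \eqref{four} and \eqref{sumrule}. Otherwise use
the classical bound
$|L_n(\cos\theta)|\lesssim\min(1,(\lambda_n\sin\theta)^{-1/2})$. It gives
$\Gamma(\vec n)\lesssim(N_1N_2N_3N_4)^{-1/2}\log(2N_1)$.
\end{proof}

\section{Proof of the quasi-invariance}\label{sec:main}

\subsection{A quadrilinear estimate}

For $f$ with spectrum in $\{n\approx M\}$, set
\[
[f]=\min\big(M^\delta\|f\|_\infty,\ M^{\frac14+\delta}\|f\|_2\big)\ge\|f\|_2 .
\]

\begin{lemma}\label{lem:quad}
Let $\kappa$ be admissible. Let $f_1,\dots,f_4$ be independent centered complex
Gaussian fields. Assume that $f_i$ has spectrum in $\{n\approx M_i\}$ and
covariance operator of norm $O(M_i^{-2\alpha})$. Then, for $p\ge2$,
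\[
\Big\|\frac{\cQ_\kappa(f_1,f_2,f_3,f_4)}{(1+\max_i[f_i])^2}\Big\|_{L^p_\omega}
\lesssim p\,(\max_iM_i)^{-\delta/4}.
\]
\end{lemma}

\begin{proof}
The positions of the conjugates play no role, so we relabel to have $M_i=N_i$. Fix
$f_3,f_4$ and apply \eqref{HW} to the bilinear form $T$ in the standard Gaussian
vectors that define $f_1$ and $f_2$.

\smallskip\noindent\textbf{The operator norm.}
By Lemma \ref{lem:symb}(b), the sum of $|\kappa|$ is $O(N_1^{2s+\epsilon}N_3^2)$
when either $(n_1,n_3)$ or $(n_2,n_4)$ is fixed. Schur's test, applied at each
point of the sphere, gives
\[
|\cQ_\kappa(f_1,f_2,f_3,f_4)|\lesssim N_1^{2s+\epsilon}N_3^2\,
\|\cS f_1\,\cS f_3\|_2\,\|\cS f_2\,\cS f_4\|_2 .
\]
Proposition \ref{prop:bil} then yields
\[
\|T\|_{op}\lesssim N_1^\epsilon(N_3/N_1)^2N_3^{-\delta/2}[f_3][f_4]
\lesssim N_1^{-\delta/4}[f_3][f_4].
\]

\smallskip\noindent\textbf{The Hilbert--Schmidt norm.}
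For fixed $f_4$, the form $T$ is a Gaussian vector as a function of $f_3$. So the
$L^p$ norm of $\|T\|_{HS}$ is $O(\sqrt p\,\Sigma)$, where $\Sigma^2$ is the
variance of $\cQ_\kappa$ with respect to $f_1,f_2,f_3$. This variance increases if
we replace the three covariances by $CN_i^{-2\alpha}\mathrm{Id}$. Different triples
$(n_1,n_2,n_3)$ are then orthogonal, and the kernel $\cK_{n_1}\cK_{n_2}\cK_{n_3}$
is diagonal on the spaces $\cE_{n_4}$. Therefore
\[
\Sigma^2\lesssim(N_1^2N_3)^{-1-2s}\,\|f_4\|_2^2\,
\sup_{n_4}\sum_{n_1,n_2,n_3}|\kappa(\vec n)|^2\,\Gamma(\vec n).
\]
The noncritical quadruples contribute $O(N_1^{4s}N_3)$ to the sum, by
\eqref{sumrule}. The critical ones contribute $O(N_1^{4s-1+\epsilon}N_3^4)$, by
Lemma \ref{lem:symb}(b) and (d). Hence
\[
\Sigma^2\lesssim\big(N_1^{-2}+N_1^{-3+\epsilon}N_3^{3-2s}\big)\|f_4\|_2^2
\lesssim N_1^{-\delta/2}[f_4]^2 .
\]
We divide \eqref{HW} by $(1+[f_3])(1+[f_4])$ and integrate in $f_3$, then in $f_4$.
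\end{proof}

\subsection{The energy estimate}

Let $Y$ be the space $\cC^\delta$. When $\alpha>\frac53$ we also allow $Y=H^{1/2}$.
In both cases $[P_Mf]\lesssim\|f\|_Y$. Set
\[
\fa(v)=1+\|v\|_{\cC^\delta}+\|v\|_{H^\sigma},\qquad\fb(v)=1+\|v\|_Y .
\]
Let $R_{>M}$ be the part of $R$ in which $\max_i\lambda_{n_i}>M$.

\begin{proposition}\label{prop:energy}
For $v=S_N\phi$, and uniformly in $N$, $M$ and $p\ge2$,
\[
\Big\|\frac{R_{>M}(v)}{\fb(v)^2}\Big\|_{L^p_\omega}\lesssim p\,M^{-\delta/8},
\qquad\Big\|\frac{F(v)}{\fa(v)^4}\Big\|_{L^p_\omega}\lesssim p .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: the quartic terms.}
The function $\cK_n(x,x)$ is constant. So a Wick contraction in $\cQ_{\kappa_j}(v)$
forces $\{n_1,n_3\}=\{n_2,n_4\}$, where $\kappa_j$ vanishes. Hence
$\cQ_{\kappa_j}(v)$ and $R_{>M}(v)$ belong to the fourth chaos. We apply Lemma
\ref{lem:dec}, decompose each factor dyadically, and use Lemma \ref{lem:quad}. This
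proves the first estimate, and it bounds the $L^p_\omega$ norm of
$\cQ_{\kappa_j}(v)/\fa^2$ by $Cp$.

\smallskip\noindent\textbf{Step 2: Wick expansion of the sextic term.}
Let $Z=\cQ_{\kappa_2}(v,v,v,|v|^2v)$. A term with two contractions is a
Wick-ordered sesquilinear form, invariant under rotations and with a real kernel.
It is thus a real combination of the $\wick{\|v_n\|_2^2}$. Terms with three
contractions are real too. None of these contributes to $\Im Z$.

Among the single contractions, those between two of the first three arguments
vanish as in Step 1. Those inside $|v|^2v$ give $2\E|v(x)|^2\,\cQ_{\kappa_2}(v)$,
which has already been estimated. The others give $4\wick{T^+}+\wick{T^-}$, where
\[
T^+=\sum_{j,k,l}\fm^+(j,k,l)\int\pi_l(\overline{v_j}v_k)\,|v|^2,\qquad
T^-=\sum_{j,k,l}\fm^-(j,k,l)\int\pi_l(v_jv_k)\,\overline v^{\,2},
\]
\[
\fm^+=\sum_{m,n}\gamma_mc_{mnl}\,\kappa_2(m,j,k,n),\qquad
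\fm^-=\sum_{m,n}\gamma_mc_{mnl}\,\kappa_2(j,m,k,n).
\]
It remains to estimate $\wick Z$ and $\Im\wick{T^\pm}$.

\smallskip\noindent\textbf{Step 3: the sixth chaos.}
By Lemma \ref{lem:dec}, it suffices to consider
\[
\cQ_{\kappa_2}\big(P_{M_1}v^1,P_{M_2}v^2,P_{M_3}v^3,
P_{M_0}(P_{M_4}v^4\,\overline{P_{M_5}v^5}\,P_{M_6}v^6)\big)
\]
divided by $\fa_*^4$, where $\fa_*=\max_i\fa(v^i)$. Let $K=\max(M_4,M_5,M_6)$, so
that $M_0\lesssim K$. Among $v^4,v^5,v^6$, select one that is localized at
frequency $K$ and fix the other two. Let $\beta\le\fa_*^2$ be the product of the
values of $\fa$ at these two.

The last argument of $\cQ_{\kappa_2}$ then equals $\beta(M_0/K)^\delta h$, where
$h$ is Gaussian. Its covariance has norm
$O((K/M_0)^{2\delta}K^{-2\alpha})=O(M_0^{-2\alpha})$, and $[h]\lesssim\fa_*$. Lemma
\ref{lem:quad} gives the bound
\[
Cp\,(M_0/K)^\delta\big(\max_{i\le3}M_i\big)^{-\delta/4}
\lesssim p\,\big(\max_{i\le6}M_i\big)^{-\delta/4},
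\]
which is summable.

\smallskip\noindent\textbf{Step 4: a cancellation.}
If we add to $\fm^\pm$ a real function of $l$ alone, then $T^\pm$ changes by a real
combination of the $\|\pi_l(|v|^2)\|_2^2$, or of the $\|\pi_l(v^2)\|_2^2$. This
does not affect $\Im\wick{T^\pm}$. In the definition of $\fm^\pm$ we may therefore
replace $\kappa_1$ by $\tilde\kappa=\kappa_1-\kappa^\pm(m,n)$, where
\[
\kappa^+=\frac{\lambda_m^{2\alpha}-\lambda_n^{2\alpha}}{\lambda_m^2-\lambda_n^2}
\one_{m\ne n},\qquad
\kappa^-=\frac{\lambda_m^{2\alpha}+\lambda_n^{2\alpha}}{\lambda_m^2+\lambda_n^2}.
\]
The symbol $\tilde\kappa$ is still admissible. We claim that the new multiplier
$\fm$ satisfies
\begin{equation}\label{loop}
\sum_{j,k}|\fm(j,k,l)|^2\,c_{jkl}\,(\lambda_j\lambda_k)^{-2\alpha}
\lesssim\lambda_l^{2\sigma}.
\end{equation}
Assume this and decouple $T^\pm$, with $v^1,v^2$ inside $\pi_l$. For fixed
$v^3,v^4$ we get a polynomial of degree two. By \eqref{loop}, its $L^2_\omega$ norm
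is at most a constant times the $H^\sigma$ norm of $v^3\overline{v^4}$ or of
$v^3v^4$, hence $O(\fa(v^3)\fa(v^4))$. Hypercontractivity and Lemma \ref{lem:dec}
then finish the proof.

\smallskip\noindent\textbf{Step 5: proof of \eqref{loop}.}
Restrict to $j\approx A$, $k\approx B$, with $B\le A$, say. It suffices to bound
this block by $A^{-\eta}\lambda_l^{2\sigma}$ for some $\eta>0$. We may assume
$c_{jkl}\ne0$. Then $A/B\lesssim\lambda_l\lesssim A$, and so
\begin{equation}\label{AB}
(A/B)^{2s}\lesssim A^{\frac12\min(s,1)}\lambda_l^{2\sigma}.
\end{equation}
By \eqref{sumrule}, a part of $\fm$ that is bounded by $X$ contributes at most
$CX^2A^{-2-2s}B^{-2s}$. Also by \eqref{sumrule},
$\sum_n\gamma_mc_{mnl}\lesssim\lambda_m^{-1-2s}$.

\smallskip\noindent\emph{Case 1: $\lambda_m\ge CA^2$.} Since $|m-n|\le l$, we have
$\lambda_n\sim\lambda_m$. If $m=n$ in $T^+$, then $|\tilde\kappa|\lesssim A^{2s}$.
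In all other cases $|\Omega|\gtrsim\lambda_m$ and
$|\Psi-\kappa^\pm\Omega|\lesssim\lambda_m^{2s}A^2$, so that
$|\tilde\kappa|\lesssim\lambda_m^{2s-1}A^2$. Summing over $m$ gives $X\lesssim1$,
which is enough.

\smallskip
In the remaining cases $m\approx M\lesssim A^2$, and there are $O(A^\epsilon)$
dyadic choices for $m$ and $n$. We have $N_1\lesssim\max(A,M)$ and $N_3\lesssim A$.

\smallskip\noindent\emph{Case 2: noncritical quadruples.} Here
$X\lesssim(N_1/M)^{2s}\lesssim A^{2s}$. The contribution is
$O(A^{-2}(A/B)^{2s})$, and we use \eqref{AB}.

\smallskip\noindent\emph{Case 3: critical quadruples with $M\gtrsim N_3$.} Using
$c_{mnl}\le2m+1$ and Lemma \ref{lem:symb}(b), we get
\[
X\lesssim A^\epsilon M^{-1-2s}N_1^{2s}N_3^2
\lesssim A^\epsilon(N_1/M)^{2s}\min(A,M).
\]
If $M\ge A$, the contribution is $O(A^{2\epsilon-2s})$. If $M<A$, it is bounded by
\[
A^{2\epsilon}(A/B)^{2s}(M/A)^2M^{-4s}\le A^{2\epsilon-\min(4s,2)}(A/B)^{2s},
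\]
and we use \eqref{AB} again.

\smallskip\noindent\emph{Case 4: critical quadruples with $M\ll N_3$.} Now $m$ is
the smallest index, $N_1\sim A$ and $|l-n|\le m$. Lemma \ref{lem:symb}(c) gives
$c_{jkl}\lesssim B/N_3$. Apply Minkowski's inequality to the sum over $m,n$, whose
weights $\gamma_mc_{mnl}$ have bounded total mass. Then apply Lemma
\ref{lem:symb}(b) to the sum over $j,k$. The contribution is at most
\[
A^{4s+\epsilon}N_3^3B\,(AB)^{-2-2s}=A^\epsilon(A/B)^{2s}\frac{N_3^3}{A^2B}.
\]
If $\lambda_l\sim A$, then $N_3\sim B$ and this is
$O(A^{2s-2\min(s,1)+\epsilon})$. If $\lambda_l\ll A$, then $B\sim A$ and
$N_3\sim\lambda_l$, and this is $O(A^\epsilon(\lambda_l/A)^3)$. Both bounds are
$O(A^{-\eta}\lambda_l^{2\sigma})$.
\end{proof}

\subsection{Bounds along the flow}

Let $q=\infty$. When $\alpha>\frac53$ we also allow $q=\frac92$. Fix $A,T>0$. For
$0\le t\le T$ consider the event
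\[
\cO_N(t)=\big\{\|\phi\|_{H^\sigma}\le A,\
\|v^N\|_{L^q([0,t];\,\cC^\delta)}\le A\big\}.
\]
On $\cO_N(0)$, let $\tau_N\le T$ be the last time at which $\cO_N(t)$ holds, and
set $\mathcal M_N=\sup_{t\le\tau_N}\|v^N(t)\|_{\cC^{3\delta/2}}$. Outside
$\cO_N(0)$ set $\mathcal M_N=0$. Constants may now depend on $A$ and $T$, but never
on $N$.

\begin{proposition}\label{prop:flow}
We have $\E\mathcal M_N\lesssim1$, and
$\E[\one_{\cO_N(t)}|D_N(t)|]\lesssim1$ uniformly in $t\le T$.
\end{proposition}

\begin{proof}
Take $Y=\cC^\delta$ if $q=\infty$, and $Y=H^{1/2}$ otherwise. In the second case
$\sigma\ge\frac12$. By the tame estimate and Gronwall's lemma, $v^N$ is bounded in
$H^\sigma$ on $[0,\tau_N]$. So on that interval $\fb(v^N)$ is bounded and
$\fa(v^N)$ is bounded in $L^q_t$. Define
\[
\cG(v)=c\Big(\frac{|F(v)|}{\fa(v)^4}+M^{\delta/8}\frac{|R_{>M}(v)|}{\fb(v)^2}
+\|v\|_{\cC^{2\delta}}^2\Big).
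\]
By Proposition \ref{prop:energy}, there is $c>0$, independent of $M$ and $N$, such
that $\E e^{\cG(S_N\phi)}\le2$. Write $\cG(t)=\cG(v^N(t))$ and
$X(t)=(\cG(t)-D_N(t))_+$. The identity \eqref{liouville} gives
\begin{equation}\label{X}
\E e^{X(t)}\le3\qquad\text{for every }t .
\end{equation}

We have $|R-R_{>M}|\le C_M\|v\|_2^4$. So we can fix $M$ large enough that
$|R(v^N(t))|\le\frac12\cG(t)+C$ on $[0,\tau_N]$. Insert \eqref{energy} into
$\cG\le D_N+X$ and note that $\cG(0)=X(0)$. This gives
\[
\cG(t)\le2X(t)+X(0)+C+C\int_0^t\fa(v^N)^4\,\cG\,dt',\qquad t\le\tau_N .
\]
By Gronwall's lemma and H\"older's inequality with $\frac1r=1-\frac4q$,
\[
\cG(t)+|D_N(t)|\lesssim1+X(0)+X(t)+\|X\|_{L^r(0,T)},\qquad t\le\tau_N .
\]
By \eqref{X}, all moments of the right side are bounded. This proves the second
claim. It also shows that, for every finite $p$, the norm $\mathcal N$ of $v^N$ in
$L^p([0,\tau_N];\cC^{2\delta})$ satisfies
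$\E[\one_{\cO_N(0)}\mathcal N]\lesssim1$.

On $[0,\tau_N]$ the function $v^N$ is bounded in $L^3$. The equation therefore
gives
\begin{equation}\label{lip}
\|\partial_tP_Kv^N\|_\infty\lesssim K^3 .
\end{equation}
Compare $\|P_Kv^N(t)\|_\infty$ with its average over $[t-K^{-4},t]$, or with its
initial value if $t<K^{-4}$. We find
\[
\|P_Kv^N(t)\|_\infty\lesssim K^{-1}+K^{\frac4p-2\delta}\mathcal N
+K^{-2\delta}\|\phi\|_{\cC^{2\delta}}.
\]
The choice $p=8/\delta$ proves the first claim.
\end{proof}

\subsection{Conclusion}

Complex conjugation preserves $\mu_\alpha$ and reverses time. So it suffices to
consider positive times.

\smallskip\noindent\textbf{Local existence.}
Take $q=\infty$ and $T=1$. For almost every $\phi$ there is an integer $A$ with
$\|\phi\|_{H^\sigma}+\sup_N\|S_N\phi\|_{\cC^\delta}\le A-1$. By Fatou's lemma,
$\mathcal M_N$ is almost surely bounded along a subsequence. Interpolating with
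\eqref{lip}, the functions $v^N:[0,\tau_N]\to\cC^\delta$ are uniformly H\"older
continuous along this subsequence. Hence $\tau_N\ge T_0(\phi)>0$. By Ascoli's
theorem, a further subsequence converges in $C([0,T_0];\cC^\delta)$ to a solution.
This proves that $\mu_\alpha(\cD_t)\to1$.

\smallskip\noindent\textbf{Absolute continuity.}
Let $\cO$ be the event that $\|\phi\|_{H^\sigma}\le A$ and that there is a solution
$u\in C([0,T];L^2)$ with $\|u\|_{L^q([0,T];\cC^\delta)}\le A-1$. Almost surely on
$\cO$, the event $\cO_N(0)$ holds for large $N$, and Gronwall's lemma gives
\[
\varepsilon_N:=\sup_{t\le\tau_N}\|v^N(t)-u(t)\|_2\lesssim
\|(1-S_N)\phi\|_2+\|(1-S_N^2)(|u|^2u)\|_{L^1_tL^2_x}\longrightarrow0 .
\]
For every $K$ and $t\le\tau_N$,
\[
\|v^N(t)\|_{\cC^\delta}\le\|u(t)\|_{\cC^\delta}+CK^2\varepsilon_N
+K^{-\delta/2}\mathcal M_N .
\]
If $\tau_N<T$, the $L^q(0,\tau_N)$ norm of the left side equals $A$. Letting
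$N\to\infty$ and then $K\to\infty$, we deduce from Proposition \ref{prop:flow} that
$\mathbb P(\cO\setminus\cO_N(T))\to0$.

Let $g:L^2\to[0,1]$ be continuous and let $L>0$. We split according to whether
$D_N(T)\le L$. By \eqref{liouville} and Proposition \ref{prop:flow},
\[
\E[\one_\cO\,g(u(T))]=\lim_N\E[\one_{\cO\cap\cO_N(T)}\,g(v^N(T))]
\le e^L\int g\,d\mu_\alpha+\frac CL .
\]
This extends to indicators of open sets. By outer regularity, and since $L$ is
arbitrary, $\mathbb P(\cO\cap\{u(T)\in E\})=0$ whenever $\mu_\alpha(E)=0$.

Take $q=\infty$, and let $A\to\infty$ and $\delta\to0$. We obtain
$(\Phi_T)_*(\mu_\alpha|_{\cD_T})\ll\mu_\alpha$. The same holds for
$\Phi_{-T}=\Phi_T^{-1}$, and (ii) follows.

\smallskip\noindent\textbf{Global solutions.}
Let $\alpha>\frac53$ and $\frac23<r<s$. By \cite{Hani}, each datum in $H^r$ gives a
global solution $u\in C(\R;H^r)$. It belongs to $L^2_{t,\rm loc}L^\infty_x$ by the
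local theory of \cite{BGT04}, so $|u|^2u\in L^1_{t,\rm loc}H^r$. It is also proved
in \cite{BGT04} that, on $\Sp$,
\[
\|e^{it\Delta}P_Kf\|_{L^4([0,T]\times\Sp)}\lesssim K^{\frac18+\epsilon}\|f\|_2 .
\]
Bernstein's inequality gives the exponent $\frac58+\epsilon$ in $L^4_tL^\infty_x$
and the exponent $1$ in $L^\infty_{t,x}$. By interpolation, the exponent in
$L^{9/2}_tL^\infty_x$ is $\frac23+\epsilon$. Duhamel's formula now shows that
$u\in L^{9/2}([0,T];\cC^\delta)$ for small $\delta$.

So, for $q=\frac92$, the probability of $\cO$ tends to $1$ as $A\to\infty$. Choose
a subsequence along which, almost surely on $\cO$, the event $\cO_N(T)$ holds for
large $N$. By Fatou's lemma, $\liminf\mathcal M_N<\infty$ almost surely along this
subsequence. Hence $u\in L^\infty([0,T];\cC^\delta)$ almost surely on $\cO$. This
gives $\mu_\alpha(\cD_T)=1$ and completes the proof of Theorem \ref{thm:qi}. \qed

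\section{Singularity of anisotropic measures}\label{sec:sing}

From now on $s>2$, $\phi$ has law $\mu_{\alpha,a}$, and $t\ne0$ is fixed. The flow
is global on $H^2$ \cite{BGT04}, and it is real analytic by Picard iteration.
Almost surely $\|P_K\phi\|_2\lesssim K^{-s}$. By the tame estimate in
$B^s_{2,\infty}$, the solution satisfies, between the times $0$ and $t$,
\begin{equation}\label{besov}
\|P_Ku\|_2+\|P_K(|u|^2u)\|_2\lesssim K^{-s},\qquad
\|P_Ku\|_\infty\lesssim K^{1-s}.
\end{equation}
In particular $V=|u|^2$ is continuous in time with values in $C^1$.

For a polynomial $\mathsf p$ on $\R^3$, we define $\mathsf p(J/\Lambda)$ by
symmetric ordering. On $\cE_n$ the components of $J/\lambda_n$ commute up to
$O(1/n)$, so this definition is multiplicative up to $O(1/n)$.

\subsection{Isolating the resonant term}

\begin{lemma}\label{lem:res}
Let $B_K=\rho(\Lambda/K)\,\mathsf p(J/\Lambda)$ with $\rho\in C_c^\infty(1,2)$. As
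$K\to\infty$, uniformly for $\tau$ between $0$ and $t$,
\[
K^{2s+1}\Big[\la B_Ku,u\ra\Big]_0^\tau
=2iK^{2s+1}\int_0^\tau\sum_n\la[V,B_K]u_n,u_n\ra\,dt'+o(1).
\]
The first term on the right is $O(\sup_{t'}\|V\|_{C^1})$, and the same bound holds
for any other function in place of $V$.
\end{lemma}

\begin{proof}
On each homogeneous part of $\mathsf p$, powers of $\Lambda/K$ can be absorbed into
$\rho$. From $[V,J_k]=-(J_kV)$ and \eqref{comm} we then get
\begin{equation}\label{comm2}
|\la[V,B_K]f,g\ra|\lesssim K^{-1}\|V\|_{C^1}\|f\|_2\|g\|_2
\end{equation}
for $f,g$ of frequency $O(K)$. Together with \eqref{besov}, this proves the last
claim.

Fix $\frac1{s-1}<\gamma<1$. Let $u^\flat=\chi(\Lambda/K^\gamma)u$, and let
$u^\sharp$ be the part of $u$ with $K/2\le\lambda_n\le4K$. At frequencies between
$K$ and $2K$, the difference
\[
|u|^2u-2|u^\flat|^2u^\sharp-(u^\flat)^2\,\overline{u^\sharp}
\]
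consists of terms with two factors $u-u^\flat$, one of them of frequency
$\gtrsim K$. By \eqref{besov}, its $L^2$ norm there is
$O(K^{-s-\gamma(s-1)})=o(K^{-s-1})$. Since $B_K$ commutes with $\Delta$,
\[
\frac d{dt}\la B_Ku,u\ra=2i\la[|u^\flat|^2,B_K]u^\sharp,u^\sharp\ra
+\mathcal P+o(K^{-2s-1}).
\]
Up to conjugation and constants, $\mathcal P$ is a sum of two terms $\int wfg$,
where $w=(\overline{u^\flat})^2$, $f=u^\sharp$, and $g$ is $B_Ku$ or $B_K^*u$.

To estimate such a term, set
$I=\int_0^\infty\int w\,(e^{\theta\Delta}f)(e^{\theta\Delta}g)\,dx\,d\theta$. Then
$|I|\lesssim K^{-2s-2}$. Both $f$ and $g$ solve the linear equation up to an error
$O(K^{-s})$ in $L^2$, so
\[
\frac{dI}{dt}=-i\int wfg+O\big(K^{-2s-2}(1+\|\partial_tw\|_\infty)\big).
\]
Since $s>2$, \eqref{besov} gives $\|\partial_tw\|_\infty=o(K)$. Hence the time
integral of $\mathcal P$ is $o(K^{-2s-1})$.

By \eqref{comm2} we may replace $|u^\flat|^2$ by $V$. By \eqref{comm2} and density,
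it remains to discard the off-diagonal terms $\la[V,B_K]u_n,u_{n'}\ra$, $n\ne n'$,
when $V=\vartheta(t)c(x)$ with $\vartheta\in C^1$ and $c$ a spherical harmonic.
Then $|n-n'|$ is bounded and $|\lambda_n^2-\lambda_{n'}^2|\gtrsim K$. An
integration by parts in time gains a factor $K^{-1}$.
\end{proof}

\subsection{Averages over great circles}

Let $\cR c(e)$ be the mean of $c$ over the circle $e^\perp$. The Funk transform
$\cR$ acts on $\cE_l$ as the scalar $L_l(0)$, which is nonzero exactly when $l$ is
even. The next lemma is a form of the averaging principle of Weinstein and
Guillemin \cite{We,Gu}.

\begin{lemma}\label{lem:funk}
Let $c\in\cE_l$, viewed as a harmonic homogeneous polynomial. On $\cE_n$ we have
$\pi_nc\,\pi_n=(\cR c)(J/\lambda_n)+o(1)$ in operator norm. Moreover, for every
polynomial $\mathsf p$,
\[
\frac1{2n+1}\operatorname{tr}_{\cE_n}
\big(\mathsf p(J/\lambda_n)\,a(J_3/\lambda_n)\big)
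\longrightarrow\int\mathsf p(e)\,a(e_3)\,de .
\]
\end{lemma}

\begin{proof}
We have $J_eG_e=nG_e$ and $(|J|^2-J_e^2)G_e=nG_e$. Hence
$\|(J_k/\lambda_n-e_k)G_e\|_2\to0$ uniformly in $e$. The second claim follows from
\eqref{beams}, after approximating $a$ by polynomials.

The maps $c\mapsto\pi_nc\,\pi_n$ and $c\mapsto c(J/\lambda_n)$ are equivariant from
$\cE_l$ to $\operatorname{End}(\cE_n)$, so they are proportional. To find the
ratio, take $c=L_l(x\cdot e)$ and evaluate both quadratic forms at $G_e$. The first
tends to $L_l(0)$, because $|G_e|^2$ concentrates on $e^\perp$. The second tends to
$L_l(1)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sing}}

Since $a'\not\equiv0$, there is $j\in\{0,1\}$ such that $a'(z)z^j$ has a nonzero
even part. Set $\mathsf b(e)=(e_1+ie_2)^2e_3^j$. Then
\[
H=\cR\big(a'(e_3)\,\mathsf b\big)
\]
is an even continuous function, and it is not identically zero. Fix a nonzero
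$\rho\ge0$ in $C_c^\infty(1,2)$ and define
\[
\beta_K(f)=K^{2s+1}\la\rho(\Lambda/K)\,\mathsf b(J/\Lambda)f,f\ra,\qquad
E=\Big\{f:\ \lim_{r\to\infty}\frac1r\sum_{i=1}^r\beta_{2^i}(f)=0\Big\}.
\]
The operator $\mathsf b(J/\Lambda)$ sends $Y_{n,k}$ to a multiple of $Y_{n,k+2}$.
So the variables $\beta_K(\phi)$ are centered. They are independent, and their
variance is $O(K^{4s+2}K^{-4\alpha}K^2)=O(1)$. By the law of large numbers,
$\mu_{\alpha,a}(E)=1$. We show that $\Phi_t\phi\notin E$ almost surely.

\smallskip\noindent\textbf{The limit of $\beta_K$ along the flow.}
Let $\rho_1(r)=\rho(r)/r$ and $c_1=2\int\rho_1(r)r^{-1-2s}\,dr>0$. Almost surely,
for every polynomial $\mathsf p$, and uniformly in $\tau$ between $0$ and $t$,
\begin{equation}\label{LLN}
K^{2s}\la\rho_1(\Lambda/K)\,\mathsf p(J/\Lambda)u(\tau),u(\tau)\ra
\longrightarrow c_1\int\mathsf p(e)\,a(e_3)\,de .
\end{equation}
Indeed, at $\tau=0$ the expectation has this limit by Lemma \ref{lem:funk}, and the
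variance is $O(K^{-2})$. By Lemma \ref{lem:res}, the left side varies by
$O(K^{-1})$ in time.

If $V$ is a finite sum of spherical harmonics, then $[V,J_k]=-(J_kV)$ and Lemma
\ref{lem:funk} give, on $\cE_n$,
\[
\lambda_n\big[\pi_nV\pi_n,\mathsf b(J/\lambda_n)\big]
=-\mathsf p(J/\lambda_n)+o(1),\qquad
\mathsf p=\sum_{k=1}^3(J_k\cR V)\,\partial_k\mathsf b .
\]
We have $\sum_kJ_k\partial_k\mathsf b=0$ and
$\sum_k\partial_k\mathsf b\,J_ka=-a'J_3\mathsf b=-2a'\mathsf b$. An integration by
parts yields
\[
\int\mathsf p\,a\,de=2\int(\cR V)\,a'\mathsf b\,de=2\int VH .
\]
We insert this and \eqref{LLN} into Lemma \ref{lem:res}. The last claim of that
lemma allows us to pass to $V=|u|^2$ by density. Almost surely,
\begin{equation}\label{anomaly}
\beta_K(\Phi_t\phi)-\beta_K(\phi)\longrightarrow-4ic_1\mathcal A(\phi),\qquad
\mathcal A(\phi)=\int_0^t\int_{\Sp}H\,|\Phi_\tau\phi|^2\,dx\,d\tau .
\end{equation}

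\smallskip\noindent\textbf{The limit does not vanish.}
The function $\mathcal A$ is real analytic on $H^2$. For small $\varepsilon$,
\[
\mathcal A(\varepsilon G_e)=\varepsilon^2t\int H|G_e|^2+O(\varepsilon^4).
\]
As $n\to\infty$ the integral tends to $\cR H(e)$, which is nonzero for some $e$. So
$\mathcal A\not\equiv0$.

Let $\mathcal Z=\{\mathcal A=0\}$ and $F_r=\bigoplus_{n\le r}\cE_n$. By Fubini's
theorem, for almost every $\phi\in\mathcal Z$ and every $r$, the set
$\mathcal Z\cap(\phi+F_r)$ has positive Lebesgue measure in $\phi+F_r$. For such a
$\phi$, analyticity forces $\mathcal A$ to vanish on $\phi+\bigcup_rF_r$. This set
is dense in $H^2$, which is impossible. Hence $\mu_{\alpha,a}(\mathcal Z)=0$.

By \eqref{anomaly}, the Ces\`aro means of $\beta_{2^i}(\Phi_t\phi)$ converge almost
surely to a nonzero limit. Therefore $(\Phi_t)_*\mu_{\alpha,a}(E)=0$, while
$\mu_{\alpha,a}(E)=1$. \qed

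\end{document}
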